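\documentclass[twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Tr}{{\rm Tr}}

\begin{document}

\title{The orders of finite translation generalized quadrangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{51E12, 51E20, 05B10, 11T23}

\begin{abstract}
Let $(s,t)$ be the order of a finite thick translation generalized
quadrangle. Payne and Thas showed that either $t=s$, or
$(s,t)=(q^a,q^{a+1})$ for a prime power $q$ and an odd integer $a$, and
that $a=1$ when $q$ is even. We prove that $a=1$ in every characteristic,
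so that
$$t=s\qquad\text{or}\qquad t=s^2.$$
Equivalently, an egg $O(n,m,q)$ exists if and only if $m=n$ or $m=2n$.
The proof rests on a congruence modulo $1+t/s$ for exponential sums over
the affine sections of an egg. It forces these sections to be graphs of
perfect nonlinear functions.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Throughout, $s\ge2$ and $t\ge2$ are integers. A \emph{generalized
quadrangle of order $(s,t)$} is a geometry of points and lines with $s+1$
points on each line and $t+1$ lines on each point, in which two points lie
on at most one line, and a point not on a line $L$ is collinear with
exactly one point of $L$. It is a \emph{translation generalized quadrangle}
if, for some point $\infty$, an abelian group of collineations fixes every
line through $\infty$ and acts regularly on the points not collinear with
$\infty$. These quadrangles were introduced by Thas \cite{Thas:1}. Their
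theory is developed in \cite[Chapter 8]{PT} and in the monograph
\cite{TTVM}.

Translation generalized quadrangles can be described by linear algebra.
Let $q$ be a prime power, let $n$ and $m$ be positive integers, and let $V$
be a vector space of dimension $2n+m$ over $\F_q$. An \emph{egg}
$O(n,m,q)$ is a family $(X_i)_{i\in I}$ of $q^m+1$ subspaces of $V$ of
dimension $n$ with the following two properties.
\begin{enumerate}
\item[(E1)] The sum of any three distinct members is direct.
\item[(E2)] Each $X_i$ lies in a subspace $T_i$ of dimension $n+m$, its
\emph{tangent space}, such that $T_i\cap X_j=0$ for all $j\ne i$.
\end{enumerate}
By \cite[8.7.1]{PT}, each egg $O(n,m,q)$ gives a translation generalized
quadrangle of order $(q^n,q^m)$, and every translation generalized
quadrangle arises from an egg in this way.

A conic over $\F_{q^n}$, regarded over $\F_q$, is an egg with $m=n$. In the
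same way an elliptic quadric in three-dimensional projective space gives an
egg with $m=2n$. Eggs with these two sets of parameters are called
generalized ovals and generalized ovoids. Many further examples of them
are known; see \cite{LP,TTVM}, and \cite{Thas:2} for recent work. Whether
any other parameters occur has been open since the beginnings of the
subject. The known restrictions are those of Payne and Thas
\cite[8.7.2]{PT}: either $m=n$, or
\begin{equation}\label{E:PT}
ma=n(a+1)\quad\text{for an odd positive integer }a,
\end{equation}
and in the second case $a=1$ if $q$ is even. This leaves, for every odd
prime power $q$, the orders $(q^3,q^4)$, $(q^5,q^6),\dots$, the smallest
being $(27,81)$.

\begin{remark}
These orders pass the standard tests for a generalized quadrangle. They
satisfy Higman's inequality $t\le s^2$, and $s+t$ divides
$st(s+1)(t+1)$; see \cite[Section 1.2]{PT}. No generalized quadrangle of
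such an order is known, so an egg with $a>1$ would have produced a
quadrangle with new parameters.
\end{remark}

We show that there is no such egg.

\begin{theorem}\label{T:main}
An egg $O(n,m,q)$ exists if and only if $m=n$ or $m=2n$.
\end{theorem}

With the correspondence recalled above, this determines all the orders.

\begin{corollary}\label{C:main}
A translation generalized quadrangle of order $(s,t)$ exists if and only if
$s$ is a prime power and $t=s$ or $t=s^2$.
\end{corollary}

The main step is Theorem \ref{T:sections}. It says that, unless $m=n$ and
$q$ is even, the points of an egg in a nonzero coset of a tangent space
form a relative difference set. We first find the numbers of differences
modulo $1+t/s$. Their least nonnegative residue turns out to equal their
average, and this determines them exactly.

The closest earlier argument of this kind that we know concerns the case
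$s=t$, where the modulus is $2$. Bagchi, Brouwer and Wilbrink \cite{BBW}
used binary codes to show that, in a generalized quadrangle of odd order
$(s,s)$ with one antiregular point, all points are antiregular. The case
$s=t$ of Theorem \ref{T:sections} is a form of their result. For $t>s$ the
modulus is at least $3$, and a second congruence then yields $t=s^2$.

Section \ref{S:eggs} collects two counting lemmas on eggs, in the language
of characters. In Section \ref{S:sums} we express the exponential sums over
the sections in terms of these counts and prove Theorem \ref{T:sections}.
Theorem \ref{T:main} is proved in Section \ref{S:proof}, which ends with
remarks on the limits of the result. The proof uses only (E1) and (E2),
and it treats all characteristics at once.

\section{Eggs and their characters}\label{S:eggs}

Let $(X_i)_{i\in I}$ be an egg $O(n,m,q)$ in $V$, and let $p$ be the
characteristic of $\F_q$. Put $s=q^n$ and $t=q^m$, so that
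$$|V|=s^2t,\qquad |X_i|=s,\qquad |T_i|=st,\qquad |I|=t+1 .$$
By (E2) and a comparison of orders,
\begin{equation}\label{E:complement}
V=T_i\oplus X_j\qquad (i\ne j).
\end{equation}
Since $|I|\ge3$, property (E1) gives $3n\le 2n+m$, that is, $n\le m$. Hence
$$\lambda:=t/s\qquad\text{and}\qquad r:=\lambda+1$$
are positive integers, and $\lambda$ is a power of $p$.

For a finite abelian group $A$ we write $\widehat A$ for its group of
complex characters. All characters below take values in $\Z[\zeta]$, where
$\zeta$ is a primitive $p$-th root of unity. For $\chi\in\widehat V$ let
$$k(\chi):=\#\{i\in I:\ \chi\text{ is trivial on }X_i\}.$$
We call $\chi$ \emph{tangent} if $\chi\ne1$ and $\chi$ is trivial on some
$T_i$.

The next two lemmas restate known facts from \cite[8.7.2]{PT}, on the
hyperplane sections of an egg and on its translation dual. We give the
short proofs.

\begin{lemma}\label{L:k}
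Let $\chi\ne1$ be a character of $V$. If $\chi$ is tangent, then
$k(\chi)=1$. Otherwise $k(\chi)=0$ or $k(\chi)=r$.
\end{lemma}

\begin{proof}
If $\chi$ is trivial on $T_i$, then it is trivial on $X_i$, and by
\eqref{E:complement} it is nontrivial on every other $X_j$. So
$k(\chi)=1$.

Now suppose that $\chi$ is not tangent and is trivial on some $X_i$. In
$V/X_i$ consider the subgroup $T_i/X_i$, of order $t$, and the $t$
subgroups $(X_i+X_j)/X_i$ with $j\ne i$, of order $s$. By (E1) and (E2),
any two of them meet only in $0$. Together they contain
$$(t-1)+t(s-1)=st-1$$
nonzero elements, so they partition the nonzero elements of $V/X_i$. The
character $\chi$ has sum $0$ over $V/X_i$ and over $T_i/X_i$. Subtracting
the second sum from the first gives
$$0=\sum_{j\ne i}\ \sum_{0\ne x\in X_j}\chi(x)=s\,(k(\chi)-1)-t .$$
Thus $k(\chi)=1+t/s=r$.
\end{proof}

For the rest of this section and in Section \ref{S:sums} we assume that
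\begin{equation}\label{E:coprime}
p\nmid r .
\end{equation}
This holds whenever $t>s$, since then $r\equiv1\bmod p$. It also holds when
$t=s$ is odd.

Fix an index $i_0\in I$, and write
$$X:=X_{i_0},\qquad T:=T_{i_0},\qquad I':=I\setminus\{i_0\}.$$
Let $\Psi$ be the set of characters of $T$ that are nontrivial on $X$. Then
$|I'|=t$ and $|\Psi|=st-t$.

\begin{lemma}\label{L:tangent}
Every $\psi\in\Psi$ has exactly one extension to $V$ that is tangent.
Moreover, $t\equiv1\bmod r$.
\end{lemma}

\begin{proof}
No extension of $\psi$ is trivial on $X$. For each $i\in I'$, exactly one
extension is trivial on $X_i$, by \eqref{E:complement}. Therefore
\begin{equation}\label{E:sumk}
\sum_{\chi|_T=\psi}k(\chi)=t .
\end{equation}
Let $\tau(\psi)$ be the number of tangent extensions of $\psi$. By
\eqref{E:sumk} and Lemma \ref{L:k} we have $\tau(\psi)\equiv t\bmod r$.
Since $r\ge2$ is prime to $t$, it follows that $\tau(\psi)\ge1$.

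The tangent characters that are nontrivial on $X$ are the nontrivial
characters of the groups $V/T_i$ with $i\in I'$. There are $t(s-1)$ of
them, because a tangent character determines its index $i$. Hence
$$\sum_{\psi\in\Psi}\tau(\psi)=t(s-1)=|\Psi| .$$
So $\tau(\psi)=1$ for every $\psi$, and $t\equiv1\bmod r$.
\end{proof}

\section{Exponential sums over the affine sections}\label{S:sums}

Let $c\in V/T$, regarded as a coset of $T$. By \eqref{E:complement}, each
$X_i$ with $i\in I'$ meets $c$ in a single vector $v_i(c)$. For $c\ne0$ we
call
$$D_c:=\{v_i(c):\ i\in I'\}$$
an \emph{affine section} of the egg. In this case the vectors $v_i(c)$ are
nonzero, so (E1) shows that
\begin{equation}\label{E:transversal}
v_i(c)-v_j(c)\notin X\qquad (i\ne j).
\end{equation}
The coset $c$ is a union of $t$ cosets of $X$. Thus $D_c$ has $t$ elements,
one in each of them.

For $\psi\in\Psi$ let $\chi_\psi$ be its tangent extension. Let $A$ be the
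character group of $V/T$, a multiplicative group of order $s$. The
extensions of $\psi$ to $V$ are the characters $\chi_\psi\varphi^{-1}$
with $\varphi\in A$. Define
$$S_\psi:=\{\varphi\in A:\ k(\chi_\psi\varphi^{-1})=r\}.$$
By Lemmas \ref{L:k} and \ref{L:tangent},
\begin{equation}\label{E:kS}
k(\chi_\psi\varphi^{-1})=
\begin{cases}
1&\text{if }\varphi=1,\\
r&\text{if }\varphi\in S_\psi,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
In particular $1\notin S_\psi$, and \eqref{E:sumk} becomes
\begin{equation}\label{E:sizeS}
1+r\,|S_\psi|=t .
\end{equation}

\begin{proposition}\label{P:sum}
For every $\psi\in\Psi$ and every nonzero $c\in V/T$,
\begin{equation}\label{E:sum}
\sum_{v\in D_c}\chi_\psi(v)=1+r\sum_{\varphi\in S_\psi}\varphi(c).
\end{equation}
\end{proposition}

\begin{proof}
For $i\in I'$ let $\varphi_i$ be the unique element of $A$ such that
$\chi_\psi\varphi_i^{-1}$ is trivial on $X_i$. Since $v_i(c)\in X_i$, we
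have $\chi_\psi(v_i(c))=\varphi_i(c)$. A given $\varphi\in A$ equals
$\varphi_i$ for exactly $k(\chi_\psi\varphi^{-1})$ indices $i\in I'$. Now
sum over $i$ and use \eqref{E:kS}.
\end{proof}

\begin{example}\label{X:classical}
Let $\Tr$ be the trace from $\F_s$ to $\F_p$. For $s$ odd, the conic in
$V=\F_s^3$ consists of $X=\F_s(0,0,1)$ and the spaces $X_i=\F_s(1,i,i^2)$
with $i\in\F_s$. Its affine sections are parabolas. For the tangent
character $(x,y,z)\mapsto\zeta^{\Tr z}$, formula \eqref{E:sum} is the usual
expression for a quadratic Gauss sum, with $r=2$ and with $S_\psi$ the set
of nonzero squares.

The elliptic quadric in $V=\F_s\times\F_{s^2}\times\F_s$ consists of
$X=\F_s(0,0,1)$ and the spaces $X_i=\F_s(1,i,i^{s+1})$ with
$i\in\F_{s^2}$. Here $r=s+1$, and \eqref{E:sum} reads
$$\sum_{i\in\F_{s^2}}\zeta^{\Tr(c\,i^{s+1})}
=1+(s+1)\sum_{b\in\F_s^\times}\zeta^{\Tr(bc)}=-s .$$
In this case $S_\psi=A\setminus\{1\}$.
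\end{example}

In both examples the sum has absolute value $\sqrt t$. We now show that the
same holds for every egg satisfying \eqref{E:coprime}.

\begin{theorem}\label{T:sections}
Assume \eqref{E:coprime}, and let $c\in V/T$ be nonzero. Every element of
$T\setminus X$ can be written as $v-w$ with $v,w\in D_c$ in exactly
$\lambda$ ways. Moreover,
\begin{equation}\label{E:flat}
\Bigl|\sum_{v\in D_c}\chi_\psi(v)\Bigr|^2=t
\qquad\text{for all }\psi\in\Psi .
\end{equation}
\end{theorem}

\begin{proof}
Define two functions on $T$ by
$$N(g):=\#\{(v,w)\in D_c\times D_c:\ v-w=g\},\qquad
N_0(g):=
\begin{cases}
t&\text{if }g=0,\\
0&\text{if }g\in X\setminus\{0\},\\
\lambda&\text{if }g\in T\setminus X.
\end{cases}$$
By \eqref{E:transversal} they agree on $X$. We have to show that $N=N_0$.

1) We compare Fourier transforms. For a function $M$ on $T$ and
$\psi\in\widehat T$, write $\widehat M(\psi)=\sum_{g\in T}M(g)\psi(g)$. If
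$\chi$ is any extension of $\psi$ to $V$, then
\begin{equation}\label{E:Nhat}
\widehat N(\psi)=\Bigl|\sum_{v\in D_c}\chi(v)\Bigr|^2 .
\end{equation}
There are three cases.

If $\psi=1$, then $\widehat N(\psi)=t^2$ and
$\widehat{N_0}(\psi)=t+\lambda(st-s)=t^2$.

If $\psi\ne1$ is trivial on $X$, then $\widehat N(\psi)=0$, because $D_c$
meets each coset of $X$ in $c$ exactly once. Also
$\widehat{N_0}(\psi)=t-\lambda s=0$.

If $\psi\in\Psi$, then $\psi$ has sum $0$ over both $T$ and $X$, so
$\widehat{N_0}(\psi)=t$. By Proposition \ref{P:sum}, the sum
$\sum_{v\in D_c}\chi_\psi(v)$ lies in $1+r\Z[\zeta]$, and so does its
complex conjugate. Hence $\widehat N(\psi)\in1+r\Z[\zeta]$. By Lemma
\ref{L:tangent}, the number $t$ lies in the same residue class.

In all three cases,
\begin{equation}\label{E:cong}
\widehat N(\psi)-\widehat{N_0}(\psi)\in r\,\Z[\zeta].
\end{equation}

2) By Fourier inversion and \eqref{E:cong}, for every $g\in T$ we have
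$$st\,\bigl(N(g)-N_0(g)\bigr)\in r\,\Z[\zeta]\cap\Z=r\Z .$$
The number $st$ is a power of $p$, so it is prime to $r$ by
\eqref{E:coprime}. Therefore
$$N(g)\equiv\lambda\pmod r\qquad\text{for all }g\in T\setminus X .$$

3) Since $N(g)\ge0$ and $\lambda=r-1$, this congruence implies
$N(g)\ge\lambda$. Thus $N\ge N_0$ on all of $T$. By the first case in 1),
the two functions have the same sum. So $N=N_0$.

Finally, \eqref{E:flat} follows from \eqref{E:Nhat}, since
$\widehat N(\psi)=\widehat{N_0}(\psi)=t$ for $\psi\in\Psi$.
\end{proof}

\begin{remark}\label{R:PN}
Theorem \ref{T:sections} says that a translate of $D_c$ is a
$(t,s,t,t/s)$ difference set in $T$ relative to $X$. After a complement to
$X$ in $T$ is chosen, this set is the graph of a function
$\F_q^m\to\F_q^n$ that is perfect nonlinear in the sense of Nyberg
\cite{Nyberg}. For $m=n$ it is a planar function in the sense of Dembowski
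and Ostrom \cite{DO}. See \cite{PSZ} for a survey of these notions.
\end{remark}

\section{The parameters of an egg}\label{S:proof}

In Section \ref{S:sums} we fixed the coset $c$ and let the character $\psi$
vary. We now fix $\psi$ and let $c$ vary. Write $\one_S$ for the indicator
function of a set $S$.

\begin{lemma}\label{L:S}
Assume \eqref{E:coprime}. Let $\psi\in\Psi$ and $S=S_\psi$. For
$\varphi\in A$ let $d(\varphi)$ be the number of pairs
$(\alpha,\beta)\in S\times S$ with $\alpha\beta^{-1}=\varphi$. Then
\begin{equation}\label{E:S}
\one_S(\varphi)+\one_S(\varphi^{-1})+r\,d(\varphi)=\lambda\,|S|
\qquad\text{for all }\varphi\ne1 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the function on $V/T$ given by
$$F(c):=\Bigl|1+r\sum_{\alpha\in S}\alpha(c)\Bigr|^2 .$$
Expand it as a linear combination of the characters in $A$. The coefficient
of $\varphi\ne1$ is
$$r\,\one_S(\varphi)+r\,\one_S(\varphi^{-1})+r^2d(\varphi).$$
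On the other hand, $F(0)=t^2$ by \eqref{E:sizeS}, and $F(c)=t$ for $c\ne0$
by \eqref{E:sum} and \eqref{E:flat}. So the same coefficient equals
$$\frac1s\sum_{c\in V/T}F(c)\,\overline{\varphi(c)}
=\frac{t^2-t}{s}=\lambda(t-1)=\lambda r\,|S| .$$
Dividing by $r$ gives \eqref{E:S}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The conic and the elliptic quadric over $\F_{q^n}$ give eggs with $m=n$
and $m=2n$. Conversely, consider an egg with $m\ne n$. As $n\le m$, we have
$t>s$. Thus \eqref{E:coprime} holds and $r\ge3$.

Choose $\psi\in\Psi$, and let $S=S_\psi$. For $\varphi\in A\setminus\{1\}$
the integer $\one_S(\varphi)+\one_S(\varphi^{-1})$ is $0$, $1$ or $2$. By
\eqref{E:S}, its residue modulo $r$ does not depend on $\varphi$. Since
$r\ge3$, the integer itself does not depend on $\varphi$. Call it $e$.
Summing over the $s-1$ elements $\varphi\ne1$, and recalling that
$1\notin S$, we obtain $2|S|=e(s-1)$. With \eqref{E:sizeS} and
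$t=\lambda s$ this gives
$$2(t-1)=e(\lambda+1)(s-1)=e\,(t+s-\lambda-1).$$
If $e=0$, then $t=1$. If $e=1$, then $t+\lambda=s+1$. Both contradict
$t>s$. Hence $e=2$, and so $\lambda=s$. This says that $t=s^2$, that is,
$m=2n$.
\end{proof}

\begin{remark}
For a generalized oval with $q$ odd we have $r=2$, $\lambda=1$ and
$|S|=(s-1)/2$. Reducing \eqref{E:S} modulo $2$ then gives two cases. If
$s\equiv3\bmod4$, the set $S$ contains exactly one of $\varphi$ and
$\varphi^{-1}$ for each $\varphi\ne1$, and $d(\varphi)=(s-3)/4$. So $S$ is
a skew Hadamard difference set. If $s\equiv1\bmod4$, then $S$ is closed
under inversion, and for $\varphi\ne1$ the number $d(\varphi)$ is $(s-5)/4$
or $(s-1)/4$ according as $\varphi$ lies in $S$ or not. So $S$ is a partial
difference set of Paley type. In both cases $S$ has the same parameters as
the set of squares in Example \ref{X:classical}.
\end{remark}

\begin{remark}
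We note three limits of these results.

(i) Assumption \eqref{E:coprime} cannot be removed from Theorem
\ref{T:sections}. If $t=s$ is even, then $v-w=w-v$. So $N(g)$ is even for
$g\ne0$, whereas $\lambda=1$.

(ii) The perfect nonlinearity of a single section does not restrict $m$
when $q$ is odd. For any $n\le m$, composing $x\mapsto x^2$ on $\F_{q^m}$
with a linear surjection onto $\F_q^n$ gives a perfect nonlinear function.
Lemma \ref{L:S} uses all the parallel sections $D_c$ together.

(iii) Corollary \ref{C:main} is false if the group in the definition of a
translation generalized quadrangle is allowed to be nonabelian. The
Hermitian quadrangle $H(4,q^2)$ has order $(q^2,q^3)$. The unipotent
radical of the stabilizer of a point fixes every line through that point
and acts regularly on the points not collinear with it.
\end{remark}

\end{document}
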